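\documentclass[a4paper, 11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regularity of soap films at junctions of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal regularity of soap films and bubble clusters at their tetrahedral singularities, in every dimension. The set of tetrahedral points is a real analytic submanifold, and the sheets are $C^{1,\lambda-1}$ up to this set, where $\lambda=\pi/\arccos(-1/3)=1.644\ldots$. The exponent is sharp: there are area minimizing films in $\R^3$ with unbounded curvature at a tetrahedral point. Moreover, a minimal film in $\R^3$ that is smooth up to such a point is flat near it. The analyticity is a case of a general theorem. If a stationary varifold of any dimension and codimension is a $C^{1,\mu}$ deformation of a nondegenerate polyhedral cone, then all of its strata are real analytic.
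\end{abstract}

\section{Introduction}

The objects of this paper are $n$-varifolds, $n\geq2$,
\begin{equation} \label{V_form}
V=\sum_{k=1}^q\theta_k|M_k|,\qquad M_k=\Phi(P_k\cap B),
\end{equation}
whose sheets $M_k$ fit together like the faces $P_k$ of a polyhedral cone. The $\theta_k$ are positive constants. Since our results are local, the ambient space will be a small neighborhood $\mathcal O$ of $0$ in $\R^d$, with a Riemannian metric $g$ such that $g_{ij}(0)=\delta_{ij}$.

To be precise, let $\mathcal P$ be a finite collection of closed convex polyhedral cones in $\R^d$. We require that faces of members are members, that any two members intersect in a common face, and that each member lies in one of the $n$-dimensional members $P_1,\ldots,P_q$. We call $\bC=P_1\cup\cdots\cup P_q$ a \emph{polyhedral cone}. The smallest member of $\mathcal P$ is a linear subspace $\Lambda$. The cone is \emph{nondegenerate} if
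\begin{equation} \label{nondeg}
\bigcap_{k\,:\,P_k\supseteq P}\op{span}P_k=\op{span}P\quad\text{for every }P\in\mathcal P.
\end{equation}
In (\ref{V_form}), $B$ is a closed ball about $0$, and $\Phi:\bC\cap B\to\R^d$ is a continuous injective map that is $C^{1,\mu}$ on each $P_k\cap B$ and satisfies $\Phi(X)=X+o(|X|)$. All the sheets meet along $\Gamma=\Phi(\Lambda\cap B)$. We assume that the first variation of $V$ is
\begin{equation} \label{firstvar}
\delta V(\zeta)=-\sum_{k=1}^q\theta_k\int_{M_k}g\big(H_k(X,T_XM_k),\zeta\big)\,d\mathcal H^n\quad\text{for all }\zeta\in C^1_c(\mathcal O;\R^d),
\end{equation}
where $H_k$ is a given vector valued function defined near $(0,\op{span}P_k)$. Stationary varifolds have $H_k=0$. In a bubble cluster, $H_k$ is a constant multiple of the unit normal.

\begin{thm} \label{mainthm}
Let $\mu\in(0,1)$, let $\bC$ be a nondegenerate polyhedral cone, and let $V$ satisfy (\ref{V_form}) and (\ref{firstvar}) with $g$ and $H_k$ smooth (real analytic). Then near $0$, $\Gamma$ is a smooth (real analytic) submanifold, and the tangent planes $T_XM_k$ are smooth (real analytic) functions of $X\in\Gamma$.
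\end{thm}

\begin{rmk}
The tangent cones of $V$ at points near $0$ are again nondegenerate polyhedral cones. So the theorem applies to the relative interior of every stratum $\Phi(P\cap B)$ near $0$. Nothing is assumed about stability or about the Jacobi fields of $\bC$. Some condition like (\ref{nondeg}) is needed, since a smooth minimal surface can be cut along any $C^{1,\mu}$ hypersurface.
\end{rmk}

The most important example is the tetrahedral cone $\bT\subset\R^3$. If $e_1,\ldots,e_4$ are unit vectors with $e_a\cdot e_b=-1/3$ for $a\neq b$, then $\bT$ is the union of the six sectors spanned by pairs of these vectors. For this cone we also find the exact regularity of the sheets. Put
\[
\vartheta=\arccos(-1/3),\qquad\lambda=\pi/\vartheta=1.644\ldots.
\]

\begin{thm} \label{thm2}
In Theorem \ref{mainthm}, let $d=n+1$, $\bC=\bT\times\R^{n-2}$, and $\theta_k=1$. Then near $0$ the second fundamental forms of the six sheets and of the four triple junctions are bounded by $C\op{dist}(X,\Gamma)^{\lambda-2}$. In particular, the sheets and the triple junctions are $C^{1,\lambda-1}$ up to $\Gamma$.
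\end{thm}

\begin{thm} \label{thm3}
Let the ambient space be Euclidean $\R^3$.
\begin{enumerate}
\item[(a)] There is a partition of the unit ball into four sets that minimizes the area of the interfaces for its boundary values and has a tetrahedral point at which none of the four triple curves is $C^{1,\beta}$ for any $\beta>\lambda-1$. The four curves and at least four of the six sheets have unbounded curvature there.
\item[(b)] In Theorem \ref{thm2}, suppose that $H_k=0$ and that $\Phi$ is $C^\infty$ on each closed sector. Then the support of $V$ coincides with $\bT$ near $0$.
\end{enumerate}
\end{thm}

These results sharpen the structure theorem for minimizing clusters, due to Taylor~\cite{Tay} for $n=2$ and to Colombo, Edelen, and Spolaor~\cite{CES} in general. That theorem says that the boundary of a cluster in $\R^{n+1}$ of least perimeter for its volumes is a disjoint union $\Sigma_0\cup\Sigma_1\cup\Sigma_2\cup\Sigma_3$, where $\Sigma_3$ is closed and has dimension at most $n-3$. Near points of $\Sigma_0$, $\Sigma_1$, and $\Sigma_2$, the boundary is $C^{1,\mu}$ diffeomorphic, for some $\mu>0$, to a hyperplane, to three half-hyperplanes meeting at equal angles, and to $\bT\times\R^{n-2}$ respectively. The Lagrange multiplier rule gives (\ref{firstvar}), and we obtain the following.

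\begin{cor}
For a minimizing cluster in $\R^{n+1}$, the set $\Sigma_2$ of tetrahedral points is a real analytic $(n-2)$-dimensional submanifold. Near each point of $\Sigma_2$, the curvatures of $\Sigma_0$ and $\Sigma_1$ are at most $C\op{dist}(X,\Sigma_2)^{\lambda-2}$, and the sheets and triple junctions are $C^{1,\lambda-1}$ up to $\Sigma_2$.
\end{cor}

Theorem \ref{mainthm} is known when $\dim\Lambda=n-1$. Nitsche~\cite{Nit} proved that the triple curves of soap films are smooth, and Kinderlehrer, Nirenberg, and Spruck~\cite{KNS} proved that triple junctions are analytic. Krummel treated any number of sheets, first for hypersurfaces~\cite{Kru} and then in any codimension~\cite{Kru2}. At tetrahedral points we know of no improvement on the $C^{1,\mu}$ regularity of~\cite{Tay,Dav,CES}, which leaves open both the higher regularity of $\Sigma_2$ and the boundedness of the curvature. Milman and Neeman~\cite{MN} had to allow for unbounded curvature in their work on multi-bubbles, and proved integral bounds for it. Non-flat symmetric films with a tetrahedral point were constructed by Huff~\cite{Huff}.

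Our proof of Theorem \ref{mainthm} starts from the idea of~\cite{KNS,Kru}. Because the sheets are not all tangent to each other, their heights determine the position of the junction. One can therefore use the heights in a hodograph transformation that fixes the junction, and then check that the transformed system is coercive. We apply such a transformation to one stratum after another, in order of dimension. The resulting system lives on a polyhedral domain, where Morrey's theory is unavailable and, by Theorem \ref{thm3}, its conclusion is false. We replace the complementing condition with a Liouville theorem, which holds on every polyhedral cone for all but finitely many H\"older exponents. This gives only an a priori estimate, but that is enough to differentiate the system along $\Gamma$.

Several other tools are borrowed. The interpolation formula in our transformation is that of Gordon and Hall~\cite{GH}, and a related parametrization of triple junctions appears in~\cite{DGK}. We use Simon's scaling proof of Schauder estimates~\cite{Sim97}, the classical method of nested domains for analyticity~\cite{Fri}, Kondrat'ev's expansions at conical points~\cite{Kon}, and the paired calibration of Lawlor and Morgan~\cite{LM}.

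The method extends to cones that are not flat. The regularity of singular sets of minimal submanifolds in analytic metrics is a basic open question; see Mazzeo and Parker~\cite{MP}. We answer it when the singular set is a submanifold along which the tangent cones are approached at a H\"older rate. This is the kind of convergence that Simon~\cite{Sim93} obtains under integrability and no-gap hypotheses. Singular sets with gaps are not treated here. Write $X=(x,y)\in\Lambda^\perp\times\Lambda$.

\begin{thm} \label{thm4}
Let $\bC=\bC_0\times\Lambda$, where $\bC_0\subset\Lambda^\perp$ is a minimal cone, not a plane, whose link is a smooth closed submanifold of positive dimension. Let $g$ be smooth (real analytic), let $\Gamma$ be a $C^{1,\mu}$ submanifold with $0\in\Gamma$ and $T_0\Gamma=\Lambda$, and let $M$ be a minimal submanifold of $\mathcal O\setminus\Gamma$. Suppose that for $Z\in\Gamma$ near $0$ and $0<t<t_0$, the set $t^{-1}(M-Z)$ coincides in $\{1/4<|x|<2,\ |y|<2\}$ with the normal graph over $\bC$ of a function $U_{Z,t}$, and that
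\[
\|U_{Z,t}-U_Z\|_{C^3}\leq Ct^\mu.
\]
Here the graph of $U_Z$ is part of a cone invariant under translations along $T_Z\Gamma$, and $U_Z\to U_0=0$ in $C^3$ as $Z\to0$. Then $\Gamma$ is smooth (real analytic) near $0$.
\end{thm}

\section{Proof of Theorem \ref{mainthm}} \label{sec:main}

Subdivide $\mathcal P$ into a collection $\mathcal S$ of simplicial cones
\[
\sigma=\Big\{\sum_{i\in I}x_ie_i+y:\ x_i\geq0,\ y\in\Lambda\Big\},
\]
where the $e_i\in\Lambda^\perp$, $i\in I$, are linearly independent. The case $I=\emptyset$ gives $\sigma=\Lambda$. Let $P(\sigma)$ be the smallest member of $\mathcal P$ containing $\sigma$. For a face $\tau$ of $\sigma$, let $p_\tau:\sigma\to\tau$ set to zero the coordinates $x_i$ that do not belong to $\tau$. These projections preserve the sets
\[
\bC_\rho=\{X\in\bC:\ x_i\leq\rho\text{ for all }i,\ |y|\leq\rho\}.
\]
A \emph{field} is a continuous map $v$ from $\bC$ or $\bC_\rho$ to $\R^d$. Its derivative $Dv$, its normal part $v^\perp$, its tangential part $v^\top$, and all H\"older norms are computed on each $n$-dimensional $\sigma$ separately. We write $Jv=(v,Dv)$ and $\int=\sum_k\theta_k\int_{P_k}d\mathcal H^n$. A \emph{test field} is a Lipschitz field with compact support in the interior, relative to $\bC$, of the domain under consideration.

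For a field $v$ and $\sigma\in\mathcal S$ we have on $\sigma$ the definition and inversion formula
\[
v_\sigma=\sum_{\tau\subseteq\sigma}(-1)^{\dim\sigma-\dim\tau}\,v\circ p_\tau,\qquad v=\sum_{\tau\subseteq\sigma}v_\tau\circ p_\tau.
\]
The function $v_\sigma$ vanishes on the proper faces of $\sigma$. We call $v$ \emph{reduced} if $v_\sigma$ is orthogonal to $P(\sigma)$ for every $\sigma\in\mathcal S$. This is a linear condition, and it is preserved by dilations and by translations along $\Lambda$. The next lemma is our hodograph transformation.

\begin{lemma} \label{hodograph}
Suppose that $\Phi$ is defined on all of $\bC$ and that $\eps=\|\Phi-\op{id}\|_{C^{1,\mu}}$ is small. Then there is a reduced field $w$ with $\|w\|_{C^{1,\mu}}\leq C\eps$ such that $F=\op{id}+w$ is bi-Lipschitz and $F(P)=\Phi(P)$ for all $P\in\mathcal P$. If $\Phi(X)=X+o(|X|)$, then $w(X)=o(|X|)$.
\end{lemma}
\begin{proof}
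Let $\pi_P$ be the orthogonal projection onto $\op{span}P$. By extending $\Phi|_P$ to $\op{span}P$, we see that $\Phi(P)$ lies in the graph of a function $f_P:\op{span}P\to P^\perp$ with $\|f_P\|_{C^{1,\mu}}\leq C\eps$.

We use induction on $\dim P$. Suppose that $w$ has been constructed on the proper faces of $P$. Take the cones $\sigma$ with $P(\sigma)=P$ in order of dimension, and on each of them put
\begin{equation} \label{defn_w}
W=\sum_{\tau\subsetneq\sigma}w_\tau\circ p_\tau,\qquad w_\sigma=f_P(\pi_P(X+W))-\pi_P^\perp W,\qquad w=W+w_\sigma.
\end{equation}
Then $w_\sigma\perp P$, and $X+w(X)$ lies on the graph of $f_P$. On a proper face of $\sigma$, $W$ equals the field already constructed, so $X+W$ is already on this graph and $w_\sigma=0$. Thus $w$ is continuous and reduced. The bound on $w$ and its behavior at $0$ follow from (\ref{defn_w}).

It remains to show that $F(P)=\Phi(P)$. On $P$, the maps $\pi_PF$ and $\pi_P\Phi$ differ from the identity by bounded maps with small Lipschitz constant. They therefore extend to homeomorphisms $G_1,G_2$ of $\op{span}P$ at bounded distance from the identity. By induction $G_2^{-1}G_1$ preserves $\partial P$, so it permutes the components of the complement of $\partial P$. The interior of $P$ is one of these components and contains arbitrarily large balls, so it is preserved. Hence $G_1(P)=G_2(P)$, and $F(P)=\Phi(P)$.
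\end{proof}

\begin{lemma} \label{control}
If $v$ is reduced, then on $\bC_\rho$ each of $\sup|v|$, $\sup|Dv|$, and $[Dv]_\alpha$ is at most $C$ times the same quantity for $v^\perp$.
\end{lemma}
\begin{proof}
We estimate $v_\sigma$ by induction on $\dim\sigma$. On $\sigma$ we have $v_\sigma=v-W$, where $W=\sum_{\tau\subsetneq\sigma}v_\tau\circ p_\tau$ has already been estimated. For each $P_k\supseteq P(\sigma)$, the function $\pi_{P_k}^\perp v|_\sigma$ is a restriction of $v^\perp$, so $\pi_{P_k}^\perp v_\sigma$ satisfies the estimate. By (\ref{nondeg}), the linear map $\xi\mapsto(\pi_{P_k}^\perp\xi)_{P_k\supseteq P(\sigma)}$ is injective on $P(\sigma)^\perp$, where $v_\sigma$ takes its values.
\end{proof}

We now derive the transformed system. After a dilation, and after cutting off $\Phi-\op{id}$ away from $0$, Lemma \ref{hodograph} applies. Let $w_t(X)=t^{-1}w(tX)$. This field is reduced and $\|w_t\|_{C^{1,\mu}(\bC_3)}\leq Ct^\mu$. By mollification, (\ref{firstvar}) holds for Lipschitz vector fields. Pulling it back by $F$ and rescaling, we find for small $t$ that
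\[
\int A_t(X,w_t,Dw_t)\cdot J\zeta=0
\]
for all test fields $\zeta$ on $\bC_3$. On each $P_k$, $A_t(X,z,p)$ is smooth (real analytic) in $(t,X,z,p)$ for small $t,z,p$. The function $A_0=A_0(p)$ is the derivative of the Euclidean area integrand.

Letting $t\to0$ gives $\int A_0(0)\cdot J\zeta=0$. That is, $\bC$ is stationary, and the outer conormals $\eta$ along each $(n-1)$-dimensional face $E$ satisfy $\sum\theta\eta=0$. The linearization of $A_0$ is
\[
DA_0(0)[Dv]\cdot J\zeta=Dv^\perp\cdot D\zeta^\perp+\op{div}v^\top\op{div}\zeta^\top-\op{tr}(Dv^\top D\zeta^\top).
\]
If $v$ is smooth on $\R^d$, the last two terms are the divergence of $\zeta^\top\op{div}v^\top-D_{\zeta^\top}v^\top$. The flux of this vector field across $E$ is
\[
(\zeta\cdot\eta)\op{div}_Ev-\eta\cdot D_{\pi_E\zeta}v.
\]
This is linear in $\eta$, so the fluxes cancel and the last two terms integrate to zero. By weak approximation the same holds for Lipschitz $v$. With $R_t=A_0(0)+DA_0(0)[p]-A_t$ we conclude that
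\begin{equation} \label{system}
\int Dw_t^\perp\cdot D\zeta^\perp=\int R_t(X,Jw_t)\cdot J\zeta.
\end{equation}
Here $R_0$ depends only on $p$ and is $O(|p|^2)$.

Next we prove the Liouville theorem. Call $u$ a \emph{Jacobi field} on $\bC$ if $u=v^\perp$ for a locally Lipschitz field $v$ and $\int Du\cdot D\zeta^\perp=0$ for all test fields. Let $L$ be the intersection of $\bC$ with the unit sphere. Let $\mathcal X$ be the closure, in the piecewise $H^1$ norm, of the normal parts of Lipschitz fields on $L$. By Rellich's theorem, the Dirichlet form on $\mathcal X$ has a complete $L^2$-orthonormal system of eigenfunctions $\varphi_j$. Write the eigenvalues as $\lambda_j(\lambda_j+n-2)$ with $\lambda_j\geq0$. Then $\lambda_j\to\infty$, and we call the $\lambda_j$ the \emph{homogeneities} of $\bC$.

Test the Jacobi equation with products of a function of $r=|X|$ and a field on $L$. This shows that $u_j(r)=\langle u(r\,\cdot),\varphi_j\rangle$ satisfies
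\[
r^2u_j''+(n-1)ru_j'=\lambda_j(\lambda_j+n-2)u_j.
\]
Since $u_j$ is bounded near $0$, it is a multiple of $r^{\lambda_j}$. Hence \emph{a Jacobi field with $|u|\leq C|X|^{1+\alpha}$ on all of $\bC$ vanishes, unless $1+\alpha$ is a homogeneity.}

The same argument applies to each of the finitely many tangent cones
\[
\bC^\tau=\bigcup_{\sigma\supseteq\tau}(\sigma+\op{span}\tau),\qquad\tau\in\mathcal S.
\]
Fix $\alpha\in(0,\mu)$ such that $1+\alpha$ is not a homogeneity of any of them, and put
\[
\|f\|_{\delta,\rho}=\sup_{\bC_\rho}|f|+\delta^\alpha[f]_{\alpha,\bC_\rho}.
\]
This norm is submultiplicative and is nondecreasing in $\delta$ and $\rho$.

\begin{lemma} \label{schauder}
There are $\eps_0>0$ and $C$ with the following property. Let $1\leq\rho<\rho+\delta\leq2$, and let $v$ be a reduced $C^{1,\alpha}$ field on $\bC_{\rho+\delta}$ such that
\begin{equation} \label{linear}
\int Dv^\perp\cdot D\zeta^\perp=\int(a\,Jv+f)\cdot J\zeta
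\end{equation}
for all test fields, where $\|a\|_{C^{0,\alpha}}\leq\eps_0$. Then
\[
\|Jv\|_{\delta,\rho}\leq C\Big(\|f\|_{\delta,\rho+\delta}+\delta^{-1}\sup_{\bC_{\rho+\delta}}|v|\Big).
\]
The last term may be replaced with $\delta^{-1-n/2}\|v^\perp\|_{L^2(\bC_{\rho+\delta})}$.
\end{lemma}
\begin{proof}
All suprema are over $\bC_{\rho+\delta}$. First let $a=0$. We claim that for every $\eps>0$,
\begin{equation} \label{claim}
\delta^\alpha[Dv^\perp]_{\alpha,\bC_\rho}\leq\eps\|Jv\|_{\delta,\rho+\delta}+C_\eps\big(\|f\|_{\delta,\rho+\delta}+\sup|Dv|\big).
\end{equation}
If not, there are $v_l,f_l,\rho_l,\delta_l$ with
\[
\|Jv_l\|_{\delta_l,\rho_l+\delta_l}=\delta_l^\alpha,\qquad[Dv_l^\perp]_{\alpha,\bC_{\rho_l}}>\eps,\qquad\|f_l\|_{\delta_l,\rho_l+\delta_l}+\sup|Dv_l|=o(\delta_l^\alpha).
\]
Choose $X_l,X_l'\in\bC_{\rho_l}$ in one $n$-dimensional $\sigma$ such that
\begin{equation} \label{osc}
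|Dv_l^\perp(X_l)-Dv_l^\perp(X_l')|>\eps r_l^\alpha,\qquad r_l=|X_l-X_l'|.
\end{equation}
Then $r_l/\delta_l\to0$. Pass to a subsequence along which $\sigma$ is fixed and each ratio $x_i(X_l)/r_l$ either is bounded or tends to infinity. Let $\tau$ be the face of $\sigma$ given by the indices of the second kind, and let $Y_l=p_\tau X_l$. Then $|X_l-Y_l|\leq Cr_l$, and $r_l^{-1}(\bC_{\rho_l+\delta_l}-Y_l)$ coincides with $\bC^\tau$ in balls whose radii tend to infinity.

On each cone containing $\tau$, let $T_l$ be the first order Taylor polynomial of $v_l$ at $Y_l$. These polynomials form a continuous field on $Y_l+\bC^\tau$. Test (\ref{linear}) with $s^{1-n}\zeta((X-Y_l)/s)$ and let $s\to0$. This gives
\[
\int_{\bC^\tau}DT_l^\perp\cdot D\zeta^\perp=\int_{\bC^\tau}f_l(Y_l)\cdot(0,D\zeta)
\]
for all test fields on $\bC^\tau$. Subtract this from (\ref{linear}). We find that
\[
\tilde v_l(X)=r_l^{-1-\alpha}(v_l-T_l)(Y_l+r_lX)
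\]
solves (\ref{linear}) with $a=0$ and with a right side that tends to zero locally uniformly. Also $\tilde v_l$ and $D\tilde v_l$ vanish at $0$, and $[D\tilde v_l]_\alpha\leq1$. A subsequence therefore converges locally in $C^1$ to a field $v$ on $\bC^\tau$ such that $|v|\leq|X|^{1+\alpha}$ and $v^\perp$ is a Jacobi field. By the choice of $\alpha$, $v^\perp=0$. This contradicts (\ref{osc}) and proves (\ref{claim}).

Combine (\ref{claim}) with Lemma \ref{control} and the interpolation inequality
\begin{equation} \label{interp}
\sup|Dv|\leq\eps\|Dv\|_{\delta,\rho+\delta}+C_\eps\delta^{-1}\sup|v|.
\end{equation}
We obtain, for every $\eps>0$,
\begin{equation} \label{onestep}
\|Jv\|_{\delta,\rho}\leq\eps\|Jv\|_{\delta,\rho+\delta}+C_\eps\big(\|f\|_{\delta,\rho+\delta}+\delta^{-1}\sup|v|\big).
\end{equation}
This remains true for $a\neq0$ if $\eps_0$ is small in terms of $\eps$, as we see by including $a\,Jv$ in $f$. It also holds with the $L^2$ term, because
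\[
\sup|v|\leq C\sup|v^\perp|\leq\eps'\delta\sup|Dv|+C_{\eps'}\delta^{-n/2}\|v^\perp\|_{L^2}.
\]
Now take $\eps=2^{-n-3}$, $\delta_i=2^{-i}\delta$, $\rho_1=\rho$, and $\rho_{i+1}=\rho_i+\delta_i$. The numbers $Q_i=\|Jv\|_{\delta_i,\rho_i}$ are bounded. They satisfy $Q_i\leq2\eps Q_{i+1}+C2^{i(1+n/2)}S$, where $S$ is the right side of the desired estimate. Iteration gives $Q_1\leq CS$.
\end{proof}

We can now differentiate along $\Lambda$. Fix a small $t$, drop it from the notation, and write $U=(X,Jw)$. For $e\in\Lambda$, the difference quotient $v=(w(\cdot+he)-w)/h$ is a reduced $C^{1,\alpha}$ field, and $\sup|v|$ is bounded independently of $h$. By (\ref{system}) it solves (\ref{linear}), with $a$ an average of $D_{(z,p)}R$ and with $f$ bounded in $C^{0,\alpha}$. Since $\|a\|_{C^{0,\alpha}}\leq Ct^\mu$, Lemma \ref{schauder} shows that $\partial_yw$ is locally $C^{1,\alpha}$ in the interior of $\bC_2$.

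Suppose that the same is known for all $y$-derivatives of order at most $k$. A derivative $v=\partial_y^\beta w$ of order $k$ is reduced and solves (\ref{linear}) with $a=D_{(z,p)}R(U)$. If $k=1$, then $f=(\partial_y^\beta R)(U)$. If $k\geq2$, then
\begin{equation} \label{faa}
f=\sum_{l=2}^k\ \sum_{\{I_1,\ldots,I_l\}}D^lR(U)[\partial_y^{I_1}U,\ldots,\partial_y^{I_l}U],
\end{equation}
where the inner sum is over the partitions of the $k$ differentiations into $l$ nonempty groups. The difference quotients of $a$ and $f$ along $\Lambda$ are locally bounded in $C^{0,\alpha}$. So Lemma \ref{schauder} applies to the difference quotients of $v$. By induction, all $y$-derivatives of $w$ are locally $C^{1,\alpha}$. Since $\Gamma$ is the graph of $w(0,\cdot)$ and the tangent planes along $\Gamma$ are the images of $\op{id}+Dw(0,\cdot)$, this proves the smooth case.

For the analytic case, halve $t$, so that all $y$-derivatives of $w$ are $C^{1,\alpha}$ on $\bC_2$. By Cauchy's estimates there is a $K$ with $\|D^lR(U)\|_{1,2}\leq K^ll!$ for $l\geq1$. For $k\geq1$ define
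\[
b_k=\frac1{k!}\sup_{0<s\leq1}\ \max_{|\beta|=k}\ s^k\|\partial_y^\beta U\|_{s/k,\,2-s}.
\]
Let $k\geq2$ and $0<s\leq1$, and put $\delta=s/k$ and $s'=s-\delta$. For $1\leq j<k$ we have $s'/j\geq\delta$, so
\[
\|\partial_y^\gamma U\|_{\delta,2-s'}\leq j!\,b_j(s')^{-j}\quad\text{for }|\gamma|=j.
\]
In particular, $|\partial_y^\beta w|\leq(k-1)!\,b_{k-1}(s')^{1-k}$ on $\bC_{2-s'}$ for $|\beta|=k$. Apply Lemma \ref{schauder} to $\partial_y^\beta w$ with $\rho=2-s$. Using (\ref{faa}) and $(s/s')^k\leq4$, we get
\[
b_k\leq Cb_{k-1}+C\sum_{l=2}^kK^l\sum_{\substack{j_1+\cdots+j_l=k\\ j_i\geq1}}b_{j_1}\cdots b_{j_l},
\]
with $C$ independent of $k$. Thus $b_k$ is at most the $k$-th Taylor coefficient of the solution $G$, with $G(0)=0$, of
\[
G(z)=b_1z+CzG(z)+\frac{CK^2G(z)^2}{1-KG(z)}.
\]
This solution is analytic near $0$ by the implicit function theorem. Hence $|\partial_y^\beta Jw|\leq C^{|\beta|+1}|\beta|!$ on $\bC_1$, and Theorem \ref{mainthm} is proved.

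\section{Proof of Theorem \ref{thm2}} \label{sec:tetra}

We first compute the homogeneities of $\bT$, by the usual method for graphs with edges of equal length~\cite{vB}. On the sector spanned by $e_a$ and $e_b$, use polar coordinates $(r,s)$ with $s\in[0,\vartheta]$ measured from $e_a$, and the unit normal $\nu_{ab}=e_a\times e_b/\sin\vartheta$. A normal field on the link $L$ is given by functions $\varphi_{ab}$ with $\varphi_{ba}(s)=-\varphi_{ab}(\vartheta-s)$. For fixed $a$, the only linear relation among the $\nu_{ab}$ is $\sum_{b\neq a}\nu_{ab}=0$. So $\mathcal X$ consists of the $H^1$ functions with $\sum_{b\neq a}\varphi_{ab}(0)=0$ for all $a$. An eigenfunction with homogeneity $\gamma$ satisfies
\[
\varphi_{ab}''+\gamma^2\varphi_{ab}=0,\qquad\sum_{b\neq a}\varphi_{ab}(0)=0,\qquad\varphi_{ab}'(0)=p_a,
\]
where $p_a$ is independent of $b$. Since $\varphi_{ab}'(\vartheta)=p_b$, we have
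\[
\gamma\sin(\gamma\vartheta)\,\varphi_{ab}(0)=p_a\cos(\gamma\vartheta)-p_b.
\]
If $\sin\gamma\vartheta\neq0$, then $p\neq0$ and $\sum_{b\neq a}p_b=3p_a\cos\gamma\vartheta$. The matrix on the left has eigenvalues $3$ and $-1$, so $\cos\gamma\vartheta=-1/3$. Therefore all homogeneities lie in
\[
\mathcal E=\{k\lambda,\ 2k\lambda\pm1:\ k\in\mathbb Z\},
\]
and their multiplicities are bounded. The elements of $\mathcal E$ in $[0,2]$ are $0$, $1$, and $\lambda$.

For $\gamma=0$ the eigenspace is three dimensional, and so it consists of the normal parts of constant vectors. For $\gamma=\lambda$ we get $p_b=-p_a$ whenever $a\neq b$, so $p=0$. The eigenfunctions are then exactly
\begin{equation} \label{mode}
\begin{gathered}
\varphi_{ab}(s)=c_{ab}\cos\lambda s,\qquad c_{ab}=c_{ba},\\
c_{12}=c_{34},\quad c_{13}=c_{24},\quad c_{14}=c_{23},\quad c_{12}+c_{13}+c_{14}=0.
\end{gathered}
\end{equation}

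\begin{lemma} \label{fourier}
Let $\gamma>1$ and $\gamma\notin\mathcal E$. Let $v$ be a Lipschitz field on $\bT\cap\overline{B_1}$ such that
\[
\int Dv^\perp\cdot D\zeta^\perp=\int f\cdot D\zeta+h\cdot\zeta
\]
for all test fields, where $r|f|+r^2|h|\leq Kr^\gamma$. Put $K'=K+\|v^\perp\|_{L^2(L)}$. Then there are numbers $c_j$ with $|c_j|\leq CK'$ such that
\[
\Big\|v^\perp(r\,\cdot)-\sum_{\lambda_j<\gamma}c_jr^{\lambda_j}\varphi_j\Big\|_{L^2(L)}\leq CK'r^\gamma\quad\text{for }0<r\leq1.
\]
The constant $C$ depends only on $\op{dist}(\gamma,\mathcal E)$.
\end{lemma}
\begin{proof}
Each $\varphi_j$ is a sinusoid on every arc, so $|\varphi_j|\leq C$ and $|\varphi_j'|\leq C\lambda_j$. Choose vectors at the four vertices of $L$ with normal parts $\varphi_j$, and interpolate their tangential parts linearly along the arcs. This gives a field $\zeta_j$ on $L$ with $\zeta_j^\perp=\varphi_j$, $|\zeta_j|\leq C$, and $|\zeta_j'|\leq C(1+\lambda_j)$.

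Let $\tau=\log r$ and $u_j(\tau)=\langle v^\perp(r\,\cdot),\varphi_j\rangle$. Testing with $\chi(\tau)\zeta_j$ gives, for $\tau<0$,
\[
u_j''-\lambda_j^2u_j=f_j'+h_j,\qquad|f_j|\leq CKe^{\gamma\tau},\quad|h_j|\leq CK(1+\lambda_j)e^{\gamma\tau}.
\]
Extend $f_j$ and $h_j$ by zero. On $e^{\gamma\tau}L^\infty(\R)$, the operators $\partial_\tau\pm\lambda_j$ have inverses of norm $|\gamma\pm\lambda_j|^{-1}$, and $\partial_\tau(\partial_\tau^2-\lambda_j^2)^{-1}$ is the average of these inverses. So the equation has a solution $\tilde u_j$ with
\[
|\tilde u_j|\leq CK|\gamma-\lambda_j|^{-1}e^{\gamma\tau}.
\]
Since $u_j$ is bounded, $u_j=\tilde u_j+c_je^{\lambda_j\tau}$ with $c_j=u_j(0)-\tilde u_j(0)$. The lemma follows from Parseval's identity, because $\sum_j|\gamma-\lambda_j|^{-2}$ is bounded in terms of $\op{dist}(\gamma,\mathcal E)$.
\end{proof}

Now let $V$ be as in Theorem \ref{thm2}. At any $Z\in\Gamma$ near $0$, the link of the cross section of the tangent cone divides the sphere into four geodesic triangles. By stationarity all their angles are $2\pi/3$, so all their sides have length $\vartheta$. The tangent cone is thus isometric to $\bC$. After an affine change of coordinates, the hypotheses hold at $Z$ with uniform bounds. It therefore suffices to prove the curvature estimate at points $F(x,y)$ with $|y|\leq|x|$.

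Let $w$ and $w_t$, $0<t\leq t_0$, be as in Section \ref{sec:main}. No subdivision of $\bC$ is needed. Let $\kappa_1=0$ if $g$ is Euclidean and $H_k=0$, and let $\kappa_1=1$ otherwise. Put
\[
m(t)=\|w_t^\perp\|_{L^2(\bC_2)}+\kappa_1t,\qquad\kappa=m(t_0).
\]
Write $R_t(X,Jw_t)=a\,Jw_t+R_t(X,0)$. Lemma \ref{schauder} gives
\begin{equation} \label{est1}
\|w_t\|_{C^{1,\alpha}(\bC_{3/2})}\leq Cm(t).
\end{equation}
The difference quotients of $w_t$ with respect to $y$ and to $\log t$ are reduced. They are bounded by $Cm(t)$ on $\bC_{5/4}$, and they solve (\ref{linear}) with $\|f\|_{C^{0,\alpha}}\leq C\kappa_1t$. Hence
\begin{equation} \label{est2}
\|\partial_yw_t\|_{C^{1,\alpha}(\bC_1)}+\|X\cdot Dw_t-w_t\|_{C^{1,\alpha}(\bC_1)}\leq Cm(t).
\end{equation}

With $t=t_0$, this shows that $|D\partial_yw|\leq C\kappa$ near $0$. Since $Dw(0)=0$, it follows that
\begin{equation} \label{slice}
|w(x,y)-w(x,0)|\leq C\kappa|X|^2.
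\end{equation}
Test the equation for $w$ with $\zeta(x)\chi(y)$, integrate by parts in $y$, and let $\chi$ tend to the Dirac mass at $0$. We find that $w(\cdot,0)$ satisfies the equation of Lemma \ref{fourier} on a fixed small ball, with
\[
|f|\leq C(|Dw|^2+\kappa r),\qquad|h|\leq C\kappa.
\]

Suppose that $|Dw|\leq C\kappa|X|^\beta$ near $0$. By (\ref{est1}) this holds with $\beta=\alpha$. Then Lemma \ref{fourier} applies with any $\gamma\neq\lambda$ such that $1<\gamma\leq\min\{1+2\beta,2\}$. The terms of homogeneity $0$ and $1$ are absent, because $w=o(|X|)$. Together with (\ref{slice}), this gives $m(t)\leq C\kappa t^{\min\{\gamma,\lambda\}-1}$. By (\ref{est1}), we may then replace $\beta$ with $\min\{\gamma,\lambda\}-1$. After finitely many steps we reach $\beta=\lambda-1>1/2$, and then we may take $\gamma=2$. We have shown that
\begin{equation} \label{expansion}
m(t)\leq C\kappa t^{\lambda-1},\qquad\|w^\perp(r\,\cdot,0)-r^\lambda\varphi\|_{L^2(L)}\leq C\kappa r^2
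\end{equation}
for some $\varphi$ of the form (\ref{mode}), possibly zero.

By (\ref{est2}) and (\ref{expansion}), the derivatives of $Dw$ in the directions of $\Lambda$ and in the radial direction are $O(|x|^{\lambda-2})$ where $|y|\leq|x|$. These directions span each triple junction of $\bC$, which gives the estimate for the triple junctions of $V$. The sheets are smooth in their interiors, and we have bounded the derivative of their unit normals in $n-1$ uniformly independent directions. The second fundamental form is symmetric and has bounded trace, so all its components are $O(|x|^{\lambda-2})$. Integrating these bounds shows that the tangent planes are H\"older continuous with exponent $\lambda-1$ up to $\Gamma$. This proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm3}}

\begin{proof}[Proof of (a)]
It suffices to find a minimizer with $\varphi\neq0$ in (\ref{expansion}). Indeed, $t^{-\lambda}w(t\,\cdot)$ is bounded in $C^1$ by (\ref{est1}), so $w^\perp=r^\lambda\varphi+o(r^\lambda)$ uniformly. By (\ref{mode}), at least four of the six numbers $c_{ab}$ are nonzero, and every index $a$ occurs among them. Thus each triple curve, and each sheet with $c_{ab}\neq0$, leaves its tangent space at the rate $r^\lambda$.

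Put $q_a=e_a/|e_1-e_2|$ and $n_{ab}=q_a-q_b$. The cone $\bT$ divides $\R^3$ into the sets
\[
E_a^0=\{X:\ q_a\cdot X<q_b\cdot X\text{ for all }b\neq a\},
\]
and $n_{ab}$ is the outer unit normal of $E_a^0$ along its interface with $E_b^0$. Consider any partition $(E_a)$ of $B_2$ into sets of finite perimeter that agrees with $(E_a^0)$ near $\partial B_2$. Let $M_{ab}$ be its interfaces, and let $\mathbf n$ be the outer normal of $E_a$ on $M_{ab}$. Apply the divergence theorem on $E_a$ to $q_a$, and to $\nabla\psi\times q_a$ with $\psi\in C_c^\infty(B_2)$. Summing over $a$ gives
\begin{gather}
\sum_{a<b}\mathcal H^2(M_{ab})-\mathcal H^2(\bT\cap B_2)=\frac12\sum_{a<b}\int_{M_{ab}}|\mathbf n-n_{ab}|^2, \label{calib}\\
\sum_{a<b}\int_{M_{ab}}(n_{ab}\times\mathbf n)\cdot\nabla\psi=0. \label{curl}
\end{gather}

Fix $\varphi_*\neq0$ of the form (\ref{mode}). Choose a Lipschitz vector field $v$ with compact support in $B_2$ that is $C^1$ on each sector of $\bT$ and has $v^\perp=\varphi_*$ on $L$. For small $\eps>0$, let $(E_a^\eps)$ minimize the area of the interfaces in $B_2$ among the partitions that agree with $((\op{id}+\eps v)(E_a^0))$ outside $B_1$. Let $M^\eps$ be the closure of its interfaces. Comparison with $((\op{id}+\eps v)(E_a^0))$ shows that both sides of (\ref{calib}) are at most $C\eps^2$ for this minimizer.

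Any $L^1$ limit $(E_a)$ as $\eps\to0$ has $\mathbf n=n_{ab}$ on $M_{ab}$. The derivative of $\sum q_a1_{E_a}$ is then the measure with density $-n_{ab}\otimes n_{ab}$ on $M_{ab}$. So $\sum q_a1_{E_a}$ is the gradient of a concave function, which must have the form $\min_a(q_a\cdot X+k_a)$. The values outside $B_1$ force the $k_a$ to be equal. Hence $E_a^\eps\to E_a^0$.

We use Taylor's theorem in its uniform form~\cite{Tay,Dav,LeoMag}. If partitions that are minimizing in $B_1$ converge to $(E_a^0)$, then near each point of $\bT\cap B_1$ their interfaces are eventually images of $\bT$ under maps that tend to the identity in $C^{1,\mu}$ on each sector, for some $\mu>0$. Compact subsets of $B_1\setminus\bT$ eventually contain no interfaces. In particular, $M^\eps$ has a tetrahedral point $Z_\eps\to0$.

Near each point of $\bT\cap B_1$, apply Lemma \ref{hodograph} to $M^\eps-Z_\eps$, using the tangent cone of $\bT$ at that point. By (\ref{calib}), the resulting field $w^\eps$ satisfies $\|D(w^\eps)^\perp\|_{L^2}\leq C\eps$. On each of these tangent cones, a piecewise constant normal field that satisfies the relations along the triple rays is the normal part of a constant vector. So the Poincar\'e and trace inequalities give a vector $\xi\perp\Lambda$ with $\|(w^\eps-\xi)^\perp\|_{L^2}\leq C\eps$. Lemma \ref{schauder}, applied to $w^\eps-\xi$, gives $|Dw^\eps|\leq C\eps$ in a smaller neighborhood.

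Thus $\mathbf n-n_{ab}=O(\eps)$ locally uniformly in $B_1$. The sheets of $M^\eps-Z_\eps$ pass through $0$, so their heights over the planes of $\bT$ are also $O(\eps)$. By Lemma \ref{schauder}, the fields $w^\eps/\eps$ are locally bounded in $C^{1,\alpha}$. Along a subsequence, the heights divided by $\eps$ therefore converge locally in $C^1$ to a Jacobi field $u$ on $\bT\cap B_1$. By (\ref{calib}), $u$ is $H^1$ on each sector.

We identify the trace of $u$ on $L$. Let $\tilde u$ be the $n_{ab}$-component of $u$ inside $B_1$ and of $v$ outside $B_1$. Divide (\ref{curl}) by $\eps$ and let $\eps\to0$. The total areas converge, so the area of $M^\eps$ in the shell $\{||X|-1|\leq\delta\}$ is at most $C\delta+o(1)$. By (\ref{calib}) and the Cauchy--Schwarz inequality, this shell contributes at most $C\sqrt\delta$ in the limit. Letting $\delta\to0$, we get
\[
\int_{\bT\setminus L}(n_{ab}\times\nabla\tilde u)\cdot\nabla\psi=0.
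\]
Take $\psi$ supported near an interior point of an arc of $L$. Stokes' theorem shows that the jump of $\tilde u$ across $L$ is constant on each arc. Since $\int_0^\vartheta\cos\lambda s\,ds=0$, the jump is orthogonal to $\varphi_*$. As $\langle u(r\,\cdot),\varphi_*\rangle$ is a multiple of $r^\lambda$, we conclude that
\begin{equation} \label{coefficient}
\langle u(r\,\cdot),\varphi_*\rangle=r^\lambda\|\varphi_*\|^2\quad\text{for }0<r<1.
\end{equation}

Finally, rotate $M^\eps-Z_\eps$ so that its tangent cone at $0$ is $\bT$. The rotation is within $C\eps$ of the identity. Along a further subsequence, it changes $u$ by a Jacobi field of homogeneity $1$, which does not affect (\ref{coefficient}). Section \ref{sec:tetra} applies to the rotated film with $t_0$ fixed and $\kappa\leq C\eps$. If $\varphi=0$ in (\ref{expansion}) for all these $\eps$, then in the limit $|\langle u(r\,\cdot),\varphi_*\rangle|\leq Cr^2$ for small $r$. This contradicts (\ref{coefficient}), since $\lambda<2$.
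\end{proof}

\begin{proof}[Proof of (b)]
By (\ref{defn_w}), $w$ is smooth on each closed sector near $0$. Suppose that it does not vanish to infinite order at $0$, and let $k\geq2$ be its order of vanishing. Then $t^{-k}w(t\,\cdot)$ converges to a nonzero reduced field, homogeneous of degree $k$. By (\ref{system}) and Lemma \ref{control}, its normal part is a nonzero Jacobi field, so $k\in\mathcal E$. But $2\cos\vartheta=-2/3$ is not an algebraic integer, so $\lambda$ is irrational and $\mathcal E$ contains no integer $k\geq2$. Hence $w$ vanishes to infinite order.

It remains to prove unique continuation. For this we change the parametrization, so that its tangential part on each circle depends only on its normal part on that circle. Keep $w$ on the four rays. On each sector use (\ref{defn_w}) with
\[
W(r,s)=(1-s/\vartheta)\,w(re_a)+(s/\vartheta)\,w(re_b).
\]
As in Lemma \ref{hodograph}, the new $\op{id}+w$ parametrizes the film. The new $w$ is smooth on each sector and vanishes to infinite order at $0$. It satisfies the equation of Lemma \ref{fourier} with $|f|\leq C|Dw|^2$ and $h=0$, and $\sup_{B_r}|Dw|\leq C\sup_{B_r}|Dw^\perp|$.

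Let $N(r)=\sup_{\rho\leq r}\|w^\perp(\rho\,\cdot)\|_{L^2(L)}$. The seventh derivatives of $w^\perp$ are bounded, so the Gagliardo--Nirenberg inequality on sectors of radius $r$ gives
\[
\sup_{B_r}|Dw^\perp|\leq C\big(r^{-1}N(r)+N(r)^{3/4}\big).
\]
Since $N(r)\leq Cr^2$, it follows that $|f|\leq CN(r)$.

Let $\gamma=2+2l\lambda$ with $l\in\mathbb N$, so that $\op{dist}(\gamma,\mathcal E)$ is positive and independent of $l$. For small $r_0$, the number $K=\sup_{r\leq r_0}(r_0/r)^\gamma N(r)$ is finite. Apply Lemma \ref{fourier} to $w(r_0\,\cdot)$. All $c_j$ with $\lambda_j<\gamma$ vanish, and so
\[
K\leq C\big(r_0K+N(r_0)\big),
\]
with $C$ independent of $l$ and $r_0$. Fix $r_0<1/(2C)$. Then $N(r)\leq2C(r/r_0)^\gamma N(r_0)$ for $r<r_0$. Letting $l\to\infty$ shows that $w=0$ near $0$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{thm4}}

We set up the transformation and the norms, and then prove (\ref{onestep}) in the new setting. Let $k=\dim\bC_0\geq2$, let $L$ be the link of $\bC_0$, and for $\rho>0$ let $\bC_\rho=\bC\cap\{|x|\leq\rho,\ |y|\leq\rho\}$. Test fields are now required to vanish near $\Lambda$. Call $v$ \emph{reduced} if $v(0,y)\perp\Lambda$ and $v(x,y)-v(0,y)$ is normal to $\bC$ at $(x,y)$. A reduced field with $v^\perp=0$ vanishes. Indeed, letting $x\to0$ along rays shows that $v(0,y)$ is everywhere tangent to $\bC_0$, and so it is zero because $\bC_0$ is not a plane.

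For $Y\in\Lambda$ let $N_Y=\bC_\rho\cap\{|y-Y|\leq|x|\}$. We use functions $f$ on $\bC_\rho\setminus\Lambda$ with the following property: for every $Y\in\Lambda\cap\bC_\rho$ there is a function $f_Y$ of $x/|x|$ such that $f-f_Y\to0$ at $Y$ in $N_Y$. Put
\[
K(f)=\sup_Y\,[f-f_Y]_{\alpha,N_Y},\qquad\|f\|_{\delta,\rho}=\sup|f|+\sup_Y\,[f_Y]_{\alpha,L}+\delta^\alpha K(f).
\]
These norms replace the H\"older norms, and ``$C^{1,\alpha}$'' now refers to Lipschitz fields with $\|Jv\|_{\delta,\rho}<\infty$. Comparing on $\{|x|=|Y-Y'|,\ y=Y\}$ gives
\begin{equation} \label{compare}
\|f_Y-f_{Y'}\|_{C^{0,\alpha}(L)}\leq CK(f)|Y-Y'|^\alpha,\qquad|f-f_Y|\leq CK(f)|X-Y|^\alpha.
\end{equation}
The identity $fh-f_Yh_Y=(f-f_Y)(h-h_Y)+f_Y(h-h_Y)+(f-f_Y)h_Y$ gives $\|fh\|_{\delta,\rho}\leq C\|f\|_{\delta,\rho}\|h\|_{\delta,\rho}$. Similarly, composition with a smooth function preserves the class, with a bound depending on two derivatives of that function. The norms are lower semicontinuous under locally uniform convergence off $\Lambda$.

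Write $\Gamma$ as the graph of $\psi:\Lambda\to\Lambda^\perp$. Define a reduced field $w=\psi(y)+u(x,y)$ by requiring that $u$ is the small normal vector with $X+w(X)\in M$. Let $Z=Y+\psi(Y)$. On $\{1/2\leq|x|\leq1,\ |y|\leq1\}$, the implicit function theorem determines $t^{-1}u(Y+tX)$ from $U_{Z,t}$ and $t^{-1}(\psi(Y+ty)-\psi(Y))$. These data converge at the rate $t^\mu$, in $C^3$ and in $C^{1,\mu}$ respectively, to $U_Z$ and $D\psi(Y)y$. So $t^{-1}u(Y+tX)$ converges at this rate in $C^{1,\mu}$ to a function of $x$ that is homogeneous of degree one. Hence $w_t$ is $C^{1,\alpha}$ in the present sense for $\alpha\leq\mu$, and its norm tends to zero with $t$.

By the second variation formula, (\ref{system}) holds with its left side replaced by the Jacobi bilinear form of $\bC$, evaluated on $w_t^\perp$ and $\zeta^\perp$. We make the same replacement in (\ref{linear}). The function $R_t$ now also depends smoothly on $x/|x|$, which is not affected by differentiation in $y$.

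For the Liouville theorem, suppose that $v^\perp$ solves the Jacobi equation on $\bC\setminus\Lambda$, with $|v|\leq C|X|^{1+\alpha}$ and $|Dv|\leq C|X|^\alpha$. Expand $v^\perp$ in eigenfunctions of the angular part of the Jacobi operator on $L$. With $r=|x|$, the coefficients satisfy
\[
\partial_r^2u_j+\frac{k-1}r\partial_ru_j+\Delta_yu_j=\frac{\kappa_j}{r^2}u_j,\qquad\kappa_j\to\infty.
\]
If $k=2$, then $\bC_0$ is a union of planes and $\kappa_j\geq0$. Let $\nu^2=\kappa_j+(k-2)^2/4$ with $\op{Re}\nu\geq0$. For $\xi\neq0$, the Fourier transform $\hat u_j(r,\xi)$ in $y$ solves an ordinary differential equation with independent solutions
\[
\mathcal I=r^{1-k/2}I_\nu(r|\xi|),\qquad\mathcal K=r^{1-k/2}K_\nu(r|\xi|),
\]
where $I_\nu,K_\nu$ are the modified Bessel functions. The Wronskians $r^{k-1}(\hat u_j'\mathcal I-\hat u_j\mathcal I')$ and $r^{k-1}(\hat u_j'\mathcal K-\hat u_j\mathcal K')$ are distributions on $\{\xi\neq0\}$ that do not depend on $r$. We have $|u_j|+|\partial_ru_j|\leq C(1+|X|)^2$. So the first Wronskian tends to zero as $r\to0$; when $k=2$ and $\nu=0$, use $\mathcal I'=O(r)$. The second tends to zero as $r\to\infty$.

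Hence $\hat u_j$ is supported at $\xi=0$. The growth bound then gives $u_j=a(r)+b(r)\cdot y$ with $|a|\leq Cr^{1+\alpha}$ and $|b|\leq Cr^\alpha$. Both $a$ and $b$ solve an Euler equation with exponents $1-k/2\pm\nu$. Fix $\alpha\in(0,\mu)$ such that neither $\alpha$ nor $1+\alpha$ is the real part of such an exponent for any $j$. Then $v^\perp=0$.

Now let $v$ be a reduced $C^{1,\alpha}$ solution of (\ref{linear}) with $a=0$. For $Y\in\Lambda$ let $T_Y=v(Y)+(Dv)_Y(X-Y)$. By (\ref{compare}), $T_Y-v(Y)$ is the blow-up of $v$ at $Y$. So $T_Y$ is reduced, is affine on $\Lambda$, has $DT_Y=(Dv)_Y$, and solves the equation with right side $\int f_Y\cdot(0,D\zeta)$. Put
\[
E=\sup\frac{|v(X)-T_Y(X)|}{|X-Y|^{1+\alpha}},\qquad S=\|f\|_{\delta,\rho+\delta}+\sup|Dv|+\delta^{-1}\sup|v|,
\]
where the first supremum is over $|Y|\leq\rho+\delta/2$ and $|X-Y|\leq\delta/2$. We claim that
\begin{equation} \label{twoclaims}
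\|Jv\|_{\delta,\rho}\leq C(\delta^\alpha E+S),\qquad\delta^\alpha E\leq\eps\|Jv\|_{\delta,\rho+\delta}+C_\eps S.
\end{equation}

For the first inequality, note that $E$ bounds the H\"older seminorm of $D(v|_\Lambda)$ at scales below $\delta/4$. The tangential part of a reduced field is the tangential part of its value at $(0,y)$, so the tangential parts of $v$, $T_Y$, and $v-T_Y$ are controlled. For the normal parts we use interior Schauder estimates for the Jacobi operator three times. Applied to $T_Y-v(Y)$ near $|x|=1$, they give $[(Dv)_Y]_{\alpha,L}\leq CS$. Applied to $v-T_Y$ on balls of radius $|x|/2$ about points of $N_Y$ with $|x|\leq\delta/8$, they give, with (\ref{compare}), the bound $C(E+\delta^{-\alpha}S)$ for the H\"older seminorm of $Dv-(Dv)_Y$ in that region. Applied to $v$ on balls of radius $\delta/16$, they give the same bound where $|x|\geq\delta/8$.

If the second inequality fails, normalize a sequence of counterexamples by $\|Jv_l\|_{\delta_l,\rho_l+\delta_l}=\delta_l^\alpha$. Then $\eps<E_l\leq C$ and $S_l=o(\delta_l^\alpha)$. Choose $X_l,Y_l$ at which the quotient defining $E_l$ exceeds $\eps$, and let $r_l=|X_l-Y_l|$. Since $\sup|Dv_l|=o(\delta_l^\alpha)$, we have $r_l/\delta_l\to0$. By (\ref{compare}), the reduced fields $r_l^{-1-\alpha}(v_l-T_{Y_l})(Y_l+r_lX)$ have derivatives bounded by $C|X|^\alpha$. A subsequence converges locally uniformly to a nonzero reduced field whose normal part solves the Jacobi equation. This contradicts the Liouville theorem.

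The interpolation inequality (\ref{interp}) also holds for the present norms. Where $|x|\geq\eps'\delta$ it follows from the usual one. Any other point can be moved radially to $|x|=\eps'\delta$, which changes $Dv$ by at most $(\eps')^\alpha\|Dv\|_{\delta,\rho+\delta}$. Together with (\ref{twoclaims}), this proves (\ref{onestep}), and the first estimate of Lemma \ref{schauder} follows as before.

The argument after Lemma \ref{schauder} used only that estimate, the equation (\ref{system}), invariance under translations along $\Lambda$, and the properties of the norms listed above. The constant in the product inequality only increases $K$ in the recursion for $b_k$. We conclude that $\psi=w(0,\cdot)$ is smooth (real analytic) near $0$, which proves Theorem \ref{thm4}.

\end{document}
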